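\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amsthm,amssymb,mathrsfs,hyperref}

\newcommand{\Qbb}{\mathbb{Q}}
\newcommand{\Zbb}{\mathbb{Z}}
\newcommand{\Cbb}{\mathbb{C}}
\newcommand{\Fbb}{\mathbb{F}}
\newcommand{\Abb}{\mathbb{A}}
\newcommand{\Pbb}{\mathbb{P}}
\newcommand{\Qbar}{\overline{\Qbb}}
\newcommand{\Zhat}{\widehat{\Zbb}}
\newcommand{\GThat}{\widehat{\mathrm{GT}}}
\newcommand{\Lbf}{\mathbf{L}}
\newcommand{\Lscr}{\mathscr{L}}
\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\Ucal}{\mathcal{U}}
\newcommand{\Vcal}{\mathcal{V}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Inn}{\operatorname{Inn}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\HH}{\operatorname{H}}
\newcommand{\Ev}{\operatorname{Ev}}
\newcommand{\smin}{\smallsetminus}

\newtheorem{theorem}{Theorem}[section]
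\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem*{maintheorem*}{Main Theorem}
\numberwithin{equation}{section}

\title{The profinite line variant of GT}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the absolute Galois group of $\Qbb$ is the automorphism group of the full geometric fundamental groups of complements of line arrangements.
Consequently, an element of the Grothendieck-Teichm\"uller group is Galois if and only if it lifts from $\Mcal_{0,5}$ to all line arrangements.
Both statements follow from an anabelian theorem: over algebraically closed fields of characteristic zero, every isomorphism between fundamental groups of projective planes with all lines removed comes from a collineation.
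\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In his \emph{Esquisse d'un Programme}, Grothendieck proposed to describe $\Gal(\Qbar|\Qbb)$ as the group of symmetries of a system of geometric fundamental groups.
The best known candidate for such a description is Drinfel'd's group $\GThat$~\cite{Drinfeld}.
It contains $\Gal(\Qbar|\Qbb)$ by Belyi's theorem~\cite{Belyi}, and the \emph{Grothendieck-Teichm\"uller conjecture} says that the two groups are equal.

For a category $\Vcal$ of geometrically integral $\Qbb$-varieties, let $\bar\pi_{\Vcal}$ be the functor $X\mapsto\pi_1(X_{\Qbar})$, with values in profinite groups and outer homomorphisms.
The Galois action gives a homomorphism
\[ \rho_{\Vcal}:\Gal(\Qbar|\Qbb)\to\Aut(\bar\pi_{\Vcal}). \]
By Harbater-Schneps~\cite{HS}, $\GThat$ is the inertia-preserving part of $\Aut(\bar\pi_{\Vcal})$ when $\Vcal$ consists of the moduli spaces $\Mcal_{0,4}$ and $\Mcal_{0,5}$.
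Recent work shows that $\GThat$ also acts on the Teichm\"uller tower in all genera, see~\cite{Schneps}.
One would like to know which further varieties, as close as possible to $\Mcal_{0,5}$, force an element of $\GThat$ to be Galois.

\subsection{Connections with the I/OM}
The question of Ihara and conjecture of Oda-Matsumoto (I/OM) asks for $\rho_{\Vcal}$ to be an isomorphism when $\Vcal$ contains all varieties.
Pop~\cite{Pop} proved this, and showed that $\Mcal_{0,4}$ and the open subvarieties of $\Mcal_{0,5}$ suffice; see Topaz~\cite{Topaz} for a mod-$\ell$ variant.
These proofs pass to the generic point and reconstruct a function field from its Galois theory.
A general reconstruction theorem of this kind is given in the recent preprint~\cite{BP}.
In a different direction, Hoshi-Mochizuki-Tsujimura~\cite{HMT} construct the conjugacy class of $\Gal(\Qbar|\Qbb)$ in $\GThat$ by group-theoretic means.

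\subsection{The category $\Lscr_0$}
The surface $\Mcal_{0,5}$ is the complement in $\Pbb^2$ of an arrangement $\Lbf_0$ of six lines, namely the line at infinity and the zeros of $xy(x-1)(y-1)(x-y)$.
Pop and Topaz~\cite{PT} had the idea of removing only further \emph{lines}.
The objects of their category $\Lscr_0$ are $\Mcal_{0,4}=\Pbb^1\smin\{0,1,\infty\}$ and the complements $\Ucal_{\Lbf}$ of the Galois-stable finite sets of lines $\Lbf\supset\Lbf_0$.
Its morphisms are the inclusions, together with the maps $x$, $y$, $x-y$ to $\Mcal_{0,4}$ wherever these are defined.

They recover $\Gal(\Qbar|\Qbb)$ as the group of those automorphisms of the pro-$\ell$ abelianization of $\bar\pi_{\Lscr_0}$ which lift to a two-step nilpotent quotient, taken modulo $\Zbb_\ell^\times$.
For the full fundamental groups, this provides a left inverse of $\rho_{\Lscr_0}$, but it does not determine the kernel of that left inverse.
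In particular, it leaves open whether an element of $\GThat$ which acts on $\bar\pi_{\Lscr_0}$ must be Galois.
We answer this question.

\begin{maintheorem*}
The map $\rho_{\Lscr_0}:\Gal(\Qbar|\Qbb)\to\Aut(\bar\pi_{\Lscr_0})$ is an isomorphism.
\end{maintheorem*}

Our general result, Theorem~\ref{thm:A}, is about a single profinite group with no additional structure.
Let $k$ be algebraically closed of characteristic zero, and let $\Pi_k$ be the fundamental group of $\Pbb^2_k$ with all lines removed.
We show that
\[ \Out(\Pi_k)=\PGL_3(k)\rtimes\Aut(k). \]
From this we deduce, in Theorem~\ref{thm:B}, that $\Gal(\Qbar|\Qbb)$ consists exactly of the elements of $\GThat$ which lift from $\Lbf_0$ to every larger arrangement.
No compatibility between the lifts is required.
Thus the Grothendieck-Teichm\"uller conjecture is \emph{equivalent} to the existence of such lifts for all elements of $\GThat$.
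We do not prove that they exist, and the conjecture itself remains open.

\subsection{Strategy of proof}
Let $\gamma$ be an automorphism of $\Pi_k$.
\begin{enumerate}
\item Cup products detect the pencils of lines. Hence $\gamma$ induces a collineation, which we may assume to be trivial.
\item We show that $\gamma$ preserves the inertia and decomposition groups of lines. It then induces an outer automorphism $\alpha$ of the absolute Galois group of $k(t)$.
\item We show that $\alpha$ lifts to the complement of any finite set of graphs of \emph{polynomials} in $t$, by induction on their degree.
\item Belyi's algorithm, run over $k(t)$, realizes every finite extension of $k(t)$ in the monodromy of such a complement. This forces $\alpha$, and then $\gamma$, to be inner.
\end{enumerate}
The main new idea is in step (3), which passes from lines to curves of arbitrary degree.
Let $R_1,\ldots,R_n$ be monic polynomials of degree $d$, and let $a_i$ be a root of $R_i$.
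For fixed $t$, the equations
\[ v=0,\qquad v=R_i(t)+(t-a_i)\,u\quad(1\le i\le n) \]
define lines in the $(u,v)$-plane.
The $u$-coordinates of their intersection points are polynomials in $t$ of degree \emph{less than $d$}.
So the induction hypothesis applies to the base of this family, while $\gamma$ acts on the plane over any fixed value of $t$.
A centralizer argument shows that the two actions fit together, and restricting to $u=0$ gives the graphs of the $R_i$.

\subsection{Comparison with earlier arguments}
In the birational setting, one passes from nilpotent quotients to the full Galois group by reconstructing all finite extensions of the function field.
This uses the Kummer classes of all rational functions on a cover.
Here only functions with divisor supported over lines are available, and steps (3) and (4) take the place of that argument.

The first two steps adapt known ideas.
The use of the fundamental theorem of projective geometry follows~\cite{PT}, and the relation between pencils and vanishing cup products is familiar for finite arrangements~\cite{LY}.
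The class of the diagonal and Dehn twists were used to detect cusps and components by Hoshi-Mochizuki~\cite{HM1,HM2}, and the use of the Hurwitz formula to recover inertia goes back at least to Tamagawa~\cite{Tamagawa}.
Since our curves have infinitely many punctures, we give direct proofs.
The centralizer argument in step (3) is close to one of Asada~\cite{Asada}, and Belyi's algorithm was applied to families by Bogomolov-Pantev~\cite{BoPa}.

\section{Preparation and results}

Throughout, $k$ is an algebraically closed field of characteristic zero.
Subgroups of profinite groups are closed and homomorphisms are continuous.
A \emph{representative} of an automorphism is any automorphism with the same outer class.

\subsection{Fundamental groups}
For a finite set $T\subset k$, put $G_T:=\pi_1(\Abb^1\smin T)$.
This is a free profinite group of rank $|T|$, and $G:=\varprojlim_T G_T$ is the absolute Galois group of $k(t)$.

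In characteristic zero, fundamental groups are unchanged by extension of the algebraically closed base field.
When only finitely many varieties are involved, we may therefore take $k=\Cbb$ and compute topologically.
We use the following standard results, and the statements obtained from them by passing to inverse limits.

\begin{fact}\label{fact:basic}
The following hold.
\begin{enumerate}
\item Let $Y$ be a smooth connected variety, and let $X\subset\Abb^1\times Y$ be the complement of $n\ge2$ disjoint sections, with fiber $F$. Then $1\to\pi_1(F)\to\pi_1(X)\to\pi_1(Y)\to1$ is exact.
\item If $Z$ is a divisor in a smooth connected variety $X$, then $\pi_1(X)$ is the quotient of $\pi_1(X\smin Z)$ by the subgroup generated by all inertia groups of the components of $Z$.
\item If a line $L\subset\Pbb^2$ meets a reduced curve $C$ transversally, then $\pi_1(L\smin C)\to\pi_1(\Pbb^2\smin C)$ is surjective.
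\item If $D$ is a factor in a free product decomposition of a profinite group $N$, then $D\cap gDg^{-1}=1$ for all $g\in N\smin D$.
\end{enumerate}
\end{fact}

Here (1) follows from the topological sequence because $\pi_1(F)$ has trivial center~\cite{Anderson}, (2) is purity of the branch locus, (3) is Zariski's theorem~\cite[Ch.~4]{Dimca}, and (4) is the theorem of Herfort-Ribes~\cite[Theorem 9.1.12]{RZ}.
By (4), if $|T|\ge2$, then $G_T$ has trivial center and each of its inertia groups is its own normalizer.
The same follows for $G$.

\subsection{Line arrangements}
An \emph{arrangement} is a nonempty finite set $\Lbf$ of lines in $\Pbb^2_k$, and $\Ucal_{\Lbf}$ denotes the complement of their union.
Taking a geometric generic point as base point, we put
\[ \Pi_{\Lbf}:=\pi_1(\Ucal_{\Lbf}),\qquad \Pi=\Pi_k:=\varprojlim_{\Lbf}\Pi_{\Lbf}. \]
The lines through a point $p\in\Pbb^2(k)$ form a projective line.
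Let $G_p$ be the absolute Galois group of its function field.
Projection from $p$ induces a surjection $\Pi\to G_p$, whose kernel we call $N_p$.

Choose affine coordinates $(x,y)$ such that the lines through $p$ are the vertical lines and the line at infinity.
We call $\Lbf$ \emph{fibered} if
\begin{equation}\label{eq:fibered}
\Ucal_{\Lbf}=\{(x,y)\ :\ x\notin T,\ y\ne a(x)\text{ for all }a\in A\},
\end{equation}
where $A$ is a finite set of polynomials of degree $\le1$, the finite set $T$ contains every point at which two members of $A$ agree, and $|A|,|T|\ge2$.
Fibered arrangements are cofinal.
For each of them we have an exact sequence $1\to N_{\Lbf}\to\Pi_{\Lbf}\to G_T\to1$, where $N_{\Lbf}$ is the fundamental group of a fiber.
The group $N_p$ is the limit of the surjective system of the $N_{\Lbf}$.

\subsection{Inertia and decomposition groups}
For a line $L$, let $I_L\subset D_L\subset\Pi$ be the inertia and decomposition groups of a prolongation of the valuation defined by $L$.
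The pair is well defined up to conjugation, and $I_L$ is procyclic and central in $D_L$.
If $q\notin L$, then projection from $q$ induces an isomorphism $D_L/I_L\cong G_q$.
If $p\in L$, then projection from $p$ maps $D_L$ to an inertia group $\bar I\subset G_p$, and maps $I_L$ isomorphically onto $\bar I$.
Hence
\begin{equation}\label{eq:decomp}
D_L=I_L\times(D_L\cap N_p)\ \xrightarrow{\ \sim\ }\ \bar I\times G_q\ \subset\ G_p\times G_q.
\end{equation}
If $L\notin\Lbf$, then the image of $D_L$ in $\Pi_{\Lbf}$ is that of $\pi_1(L\cap\Ucal_{\Lbf})$.
If moreover $\Lbf$ is fibered and $L$ is vertical, this image is $N_{\Lbf}$.

\subsection{Main results}
A \emph{collineation} $\Pbb^2(k)\to\Pbb^2(k')$ is a bijection taking lines to lines.
By the fundamental theorem of projective geometry~\cite{Artin}, it comes from a field isomorphism followed by a projective linear map.
It therefore defines an isomorphism of schemes which respects lines, and so an outer isomorphism $\Pi_k\to\Pi_{k'}$.

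\begin{maintheorem}\label{thm:A}
Let $k,k'$ be algebraically closed fields of characteristic zero.
Up to an inner automorphism, every isomorphism $\Pi_k\to\Pi_{k'}$ is induced by a unique collineation $\Pbb^2(k)\to\Pbb^2(k')$.
\end{maintheorem}

Now take $k=\Qbar$.
We regard $\GThat$ as a closed subgroup of $\Out(\Pi_{\Lbf_0})$.
It contains $\Gal(\Qbar|\Qbb)$, acting in the usual way, and preserves the conjugacy class of the inertia groups of each of the six lines~\cite{HS}.

\begin{maintheorem}\label{thm:B}
For $\sigma\in\GThat$, the following are equivalent.
\begin{enumerate}
\item $\sigma$ lies in $\Gal(\Qbar|\Qbb)$.
\item $\sigma$ lifts to an automorphism of $\Pi_{\Qbar}$.
\item For every arrangement $\Lbf\supset\Lbf_0$, there are an arrangement $\Lbf'\supset\Lbf_0$ and an isomorphism $\Pi_{\Lbf}\to\Pi_{\Lbf'}$ lifting $\sigma$, under which the inertia groups of the lines of $\Lbf$ correspond to those of the lines of $\Lbf'$.
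\end{enumerate}
Moreover, for every finite \'etale cover $Y$ of $\Pbb^1_{\Qbar}\smin\{0,1,\infty\}$ there is a single arrangement $\Lbf$ such that every $\sigma\in\GThat$ satisfying the condition in (3) for this $\Lbf$ takes $Y$ to a Galois conjugate of $Y$.
\end{maintheorem}

\section{Cohomology}

We write $\HH^i(-):=\HH^i(-,\Fbb_2)$.

\subsection{Kummer classes and residues}
For a set $X$, let $\Ev(X)$ be the $\Fbb_2$-vector space of finite subsets of $X$ of even cardinality.
Since $\Ucal_{\Lbf}$ has trivial Picard group, Kummer theory identifies $\HH^1(\Pi_{\Lbf})$ with $\Ev(\Lbf)$.
Thus an element of $\HH^1(\Pi)$ is an even set of lines, namely the set of lines on whose inertia groups it is nontrivial.
The subspace $\HH^1(G_p)$ consists of the even sets of lines through $p$.

An open subgroup $H\subset G_p$ corresponds to a smooth projective curve $C_H$.
We have $\HH^2(H)=0$, and taking the branch locus of a class gives an exact sequence
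\begin{equation}\label{eq:curve}
0\to\HH^1(C_H)\to\HH^1(H)\to\Ev(C_H(k))\to0.
\end{equation}
Finally, let $I\cong\Zhat$ have generator $\iota$, and let $D$ be any profinite group.
The K\"unneth formula gives a \emph{residue map} $\partial:\HH^2(I\times D)\to\HH^1(D)$ with
\begin{equation}\label{eq:residue}
\partial(\omega\cup\omega')=\omega(\iota)\cdot\omega'|_D+\omega'(\iota)\cdot\omega|_D.
\end{equation}

\subsection{Pencils}
For an open subgroup $H\subset\Pi$, write $H_p$ for its image in $G_p$.
Then $\HH^1(H_p)$ is the subspace of $\HH^1(H)$ of classes vanishing on $H\cap N_p$.
It is infinite, and it is \emph{isotropic}, meaning that the cup product of any two of its elements is zero.
If $q\ne p$, then the image of $\HH^1(G_p)$ in $\HH^1(H)$ is not contained in $\HH^1(H_q)$, as one sees by evaluating on the inertia group of a general line through $p$.

\begin{proposition}\label{prop:isotropic}
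The maximal infinite isotropic subspaces of $\HH^1(H)$ are exactly the subspaces $\HH^1(H_p)$, for $p\in\Pbb^2(k)$.
\end{proposition}
\begin{proof}
It suffices to show that an infinite isotropic subspace $W$ lies in some $\HH^1(H_p)$.
Call a line $L$ \emph{active} if some element of $W$ is nontrivial on $H\cap I_L$, for some choice of $I_L$.
There are infinitely many active lines.
Otherwise, $W$ would come from an open subgroup of some $\Pi_{\Lbf}$, and these groups are finitely generated.

Let $\omega\in W$, and choose $\Lbf$ such that $H$ is the preimage of a subgroup $H_{\Lbf}\subset\Pi_{\Lbf}$ through which $\omega$ factors.
Let $L\notin\Lbf$ be active.
Then $I_L\subset H$ and $\omega$ vanishes on $I_L$.
Applying~\eqref{eq:residue} to $H\cap D_L$, we find
\begin{equation}\label{eq:active}
\omega|_{H\cap D_L}=0\quad\text{for some choice of $D_L$.}
\end{equation}
If $\omega\ne0$, it follows that $D_L\to\Pi_{\Lbf}$ is not surjective.
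By Fact~\ref{fact:basic}(3), $L$ passes through one of the finitely many multiple points of $\Lbf$.
Hence some point $p$ lies on infinitely many active lines.

Now let $\omega\in W$ be arbitrary, and choose $\Lbf$ as above and fibered with respect to $p$.
Choose an active line $L\notin\Lbf$ through $p$.
Both $D_L$ and $N_p$ have image $N_{\Lbf}$, so~\eqref{eq:active} shows that $\omega$ vanishes on $H\cap N_p$.
\end{proof}

\subsection{The associated collineation}\label{subsec:collineation}
Let $p,q,r$ be distinct points.
If they are collinear, then $\HH^1(G_p)\cap(\HH^1(G_q)+\HH^1(G_r))=0$.
If they are not, this intersection has exactly one nonzero element, namely the pair of lines $\{pq,pr\}$.
Indeed, a line through $p$ which occurs in an element of $\HH^1(G_q)+\HH^1(G_r)$ must contain $q$ or $r$, and in the non-collinear case $\{pq,pr\}=\{pq,qr\}+\{pr,qr\}$.

By Proposition~\ref{prop:isotropic}, an isomorphism $\Pi_k\to\Pi_{k'}$ induces a bijection $\Pbb^2(k)\to\Pbb^2(k')$, and by the previous paragraph this bijection is a collineation.
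It depends only on the outer class of the isomorphism.
If the isomorphism is induced by a collineation, we recover that collineation.

Call an automorphism of $\Pi$ \emph{normalized} if it preserves each $\HH^1(G_p)$.
To prove Theorem~\ref{thm:A}, it remains to show that a normalized automorphism is inner.
\emph{From here through \S\ref{subsec:proofA}, we fix a normalized automorphism $\gamma$.}
It fixes every class $\{pq,pr\}$, so it acts trivially on $\HH^1(\Pi)$.

\begin{lemma}\label{lem:Np}
One has $\gamma(N_p)=N_p$ for every $p$.
\end{lemma}
\begin{proof}
Let $M$ be the image of $\gamma(N_p)$ in $G_p$, a normal subgroup.
Let $J\subset G_p$ be open and normal, with preimage $H\subset\Pi$, and put $H':=\gamma^{-1}(H)$.
The subspace $\HH^1(J)\subset\HH^1(H)$ is the unique maximal infinite isotropic subspace containing the image of $\HH^1(G_p)$.
So its pullback under $\gamma$ is $\HH^1(H'_p)$.
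Hence every element of $\HH^1(J)$ vanishes on $H\cap\gamma(N_p)$, that is, on $J\cap M$.

Since $[M,J]\subset J\cap M$, the group $M$ acts trivially on $\HH^1(J)$.
But $G_p/J$ acts faithfully on $\Ev(C_J(k))$, so $M\subset J$ by~\eqref{eq:curve}.
As $J$ is arbitrary, $M=1$.
Thus $\gamma(N_p)\subset N_p$, and the same holds for $\gamma^{-1}$.
\end{proof}

\section{The local theory}

This section is devoted to the following result.

\begin{theorem}\label{thm:local}
For every line $L$, some representative of $\gamma$ preserves both $I_L$ and $D_L$.
\end{theorem}

In the proof, $(x,y)$ are affine coordinates, and $p,q$ are the centers of the projections $x,y$.
By Lemma~\ref{lem:Np}, $\gamma$ induces automorphisms $\gamma_p$ of $G_p$ and $\gamma_q$ of $G_q$.

\subsection{Inertia in a pencil}

\begin{lemma}\label{lem:pencil-inertia}
The automorphism $\gamma_p$ takes every inertia group of $G_p$ to a conjugate of itself.
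\end{lemma}
\begin{proof}
For open subgroups $H\subset G_p$ and $J\subset G_q$, let $\Pi_{H,J}\subset\Pi$ be the preimage of $H\times J$, and let $K(H,J)$ be the kernel of the cup product
\[ \HH^1(H)\otimes\HH^1(J)\to\HH^2(\Pi_{H,J}). \]
We claim that $\HH^1(C_H)$ is the smallest subspace $W\subset\HH^1(H)$ such that $K(H,J)\subset W\otimes\HH^1(J)$ for all $J$.

Let $\sum\omega_i\otimes\omega_i'\in K(H,J)$, with the $\omega_i'$ linearly independent.
If $I\subset H$ is an inertia group, then $I\times J$ lifts to a subgroup of $\Pi_{H,J}$ by~\eqref{eq:decomp}.
By~\eqref{eq:residue}, every $\omega_i$ vanishes on $I$.
Thus $\omega_i\in\HH^1(C_H)$.

Conversely, let $J$ correspond to $H$ under $x=y$.
Then $\Pi_{H,J}$ is the limit of the fundamental groups of the preimages of the $\Ucal_{\Lbf}$ in $C_H\times C_H$.
For large $\Lbf$, such a preimage misses the diagonal and a fiber of each projection.
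So the $(1,1)$-component of the class of the diagonal vanishes on it.
As $\HH^2$ of a fundamental group injects into $\HH^2$ of the variety, this component lies in $K(H,J)$.
By Poincar\'e duality it is a nondegenerate tensor in $\HH^1(C_H)^{\otimes2}$, and the claim follows.

Write $H^\gamma:=\gamma_p(H)$.
By the claim, $\gamma_p$ identifies $\HH^1(C_H)$ with $\HH^1(C_{H^\gamma})$ for every $H$.
In particular, it preserves genera and induces isomorphisms
\[ \Ev(C_H(k))\cong\Ev(C_{H^\gamma}(k)). \]
These preserve cardinality, because the Hurwitz formula expresses the number of branch points of a double cover in terms of genera.
Two distinct pairs of points meet if and only if their sum is a pair.
A maximal infinite family of pairs, any two of which meet, consists of all pairs through one point.
Hence the isomorphism above comes from a unique bijection $C_H(k)\to C_{H^\gamma}(k)$.

By uniqueness, these bijections are compatible with conjugation.
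They are also compatible with inclusions of open subgroups, since corestriction induces the push-forward of divisors on $\Ev$.
We obtain a $\gamma_p$-equivariant permutation of $\varprojlim_H C_H(k)$, and the stabilizers of the elements of this set are the inertia groups.
For $H=G_p$ the bijection is the identity, because $\gamma$ acts trivially on $\HH^1(\Pi)$.
\end{proof}

\subsection{Dehn twists}\label{subsec:twists}
Let $L$ be the line $x=0$.
Consider a fibered arrangement $\Lbf$ as in~\eqref{eq:fibered} with $0\in T$, such that $A$ contains the constants $0,1,2$ and the constant $a(0)$ for every $a\in A$.
These arrangements are still cofinal.

We describe $\Pi_{\Lbf}$ near $L$, working over $\Cbb$.
Let $F$ be the fiber over a small $\epsilon>0$.
Cut $F$ along disjoint small circles centered at the points of $A(0)$.
This gives punctured discs $F_1,\ldots,F_r$ and an unbounded piece $F_0$.
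Choose a base point $y_0\in F_0$, and let $j\in\Pi_{\Lbf}$ be the loop $(\epsilon e^{i\theta},y_0)$.
Conjugation by $j$ acts on $\pi_1(F)=N_{\Lbf}$ as the product of the Dehn twists along the circles.

Let $D_i\subset N_{\Lbf}$ be the closure of the fundamental group of $F_i$.
The inertia and decomposition groups of $L$ in $\Pi_{\Lbf}$ are $\langle j\rangle$ and $\langle j\rangle\times D_0$.
The projection $y:\Pi_{\Lbf}\to G_{A(0)}$ is an isomorphism on $D_0$, and maps each $D_i$ with $i\ge1$ into an inertia group.
Also, $D_0$ is a free factor of $N_{\Lbf}$, since the boundary of a punctured disc is part of a basis of its fundamental group.

\begin{lemma}\label{lem:twists}
In this situation, the following hold.
\begin{enumerate}
\item The centralizer of $j$ in $N_{\Lbf}$ is $D_0$.
\item Suppose that $g\in N_{\Lbf}$ generates a pro-$2$ group and commutes with $nj^\lambda$, for some $n\in N_{\Lbf}$ and $\lambda\in\Zhat^\times$. Then $g$ is conjugate in $N_{\Lbf}$ to an element of some $D_i$.
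\end{enumerate}
\end{lemma}
\begin{proof}
Let $F'\to F$ be the pointed cover defined by an open subgroup $H\subset N_{\Lbf}$, and let $\Sigma$ be the preimage of $y_0$.
The components $c$ of the preimages of the circles cut $F'$ into pieces.
No piece is compact, so the $c$ are linearly independent in $\HH_1(F';\Zbb)\subset\HH_1(F',\Sigma;\Zbb)$.
Lifting loops to paths and extending by continuity, we attach a class $[z]\in\HH_1(F',\Sigma;\Zbb_2)$ to every $z\in N_{\Lbf}$.
For sufficiently divisible $e>0$, the $e$-th power of the monodromy lifts to a product of nonzero powers of the twists along the $c$.
Therefore, for $\lambda\in\Zhat^\times$,
\[ [j^{e\lambda}zj^{-e\lambda}]=[z]+\lambda\sum_c e_c\,\langle[z],c\rangle\,c,\qquad e_c\in\Zbb\smin\{0\}. \]
If the left side equals $[z]$, then all intersection numbers $\langle[z],c\rangle$ vanish.

For (1), let $z$ commute with $j$, and take $H$ normal.
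The vanishing of the intersection numbers shows that the lift of $z$ ends in the piece where it starts.
Thus $z\in D_0H$.
As $H$ is arbitrary, $z\in D_0$.

For (2), let $H_1\subset N_{\Lbf}$ be open and normal, and take $H=H_1\langle g\rangle$.
For sufficiently divisible $e$ we have $(nj^\lambda)^e\in Hj^{e\lambda}$, as one sees modulo an open characteristic subgroup of $N_{\Lbf}$ contained in $H$.
Hence $j^{e\lambda}gj^{-e\lambda}$ is conjugate to $g$ in $H$, and so $\langle[g],c\rangle=0$ for all $c$.
A homomorphism $H\to\Fbb_2$ which vanishes on the fundamental groups of all pieces is a sum of intersection numbers with some of the $c$, so it kills $g$.
Since $H/H_1$ is a cyclic $2$-group generated by $g$, the group of some piece must surject onto $H/H_1$.
Thus $g$ is conjugate to an element of some $D_i$ modulo $H_1$.
The assertion follows by compactness.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:local}}
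Choose coordinates so that $L$ is $x=0$.
Put $D:=D_L\cap N_p$, and let $\iota$ generate $I_L$.
For $\Lbf$ as in \S\ref{subsec:twists}, we choose the topological description so that $I_L$ and $D$ have images $\langle j\rangle$ and $D_0$.
By Lemma~\ref{lem:pencil-inertia}, after changing the representative we have
\[ \gamma(\iota)=n\iota',\qquad n\in N_p,\quad\text{$\iota'$ a generator of $I_L$.} \]

Since $\gamma$ preserves $N_p$ and $N_q$, the group $\gamma(D)$ lies in $N_p$ and maps onto $G_q$.
Take an element of $\gamma(D)$ mapping to a product of inertia generators at $y=0$ and $y=1$, and let $g$ be its $2$-primary part.
Then $g$ commutes with $\gamma(\iota)$.
Its image in $G_{A(0)}$ lies in no inertia group: this is visible in the abelianization modulo $2$, because there are at least four punctures, counting $\infty$.
By Lemma~\ref{lem:twists}(2), the image of $g$ in each $N_{\Lbf}$ is conjugate into $D_0$.
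By compactness, $g$ is conjugate in $N_p$ to an element of $D$.
Composing $\gamma$ with this conjugation, and changing $n$ accordingly, we may assume that $g\in D$.

Now $\iota'$ commutes with $g$, and hence so does $n$.
By Fact~\ref{fact:basic}(4), the image of $n$ in $N_{\Lbf}$ lies in $D_0$.
On the other hand, $n\in N_q$, since $I_L\subset N_q=\gamma(N_q)$.
As $y$ is injective on $D_0$, the image of $n$ in every $N_{\Lbf}$ is trivial.
So $n=1$ and $\gamma(I_L)=I_L$.

Finally, the centralizer of $I_L$ in $\Pi$ has the same image in $G_p$ as $I_L$, and its intersection with $N_p$ is $D$ by Lemma~\ref{lem:twists}(1).
It therefore equals $D_L$, and $\gamma(D_L)=D_L$.\qed

\subsection{The automorphism $\alpha$}\label{subsec:alpha}
By Theorem~\ref{thm:local} and Fact~\ref{fact:basic}(2), $\gamma$ descends to the fundamental group of the complement of any set of lines.

Fix coordinates $(x,y)$ from now on.
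They identify both $G_p$ and $G_q$ with $G$.
Applying Theorem~\ref{thm:local} to the line $x=y$, we see that $\gamma_p$ and $\gamma_q$ define the same element
\[ \alpha\in\Out(G). \]
If $L$ is vertical, then $y$ identifies $D_L/I_L$ with $G$, and a representative of $\gamma$ which preserves $D_L$ induces $\alpha$ on this quotient.
By Lemma~\ref{lem:pencil-inertia}, $\alpha$ fixes every conjugacy class of inertia groups.
It thus induces an element $\alpha_T\in\Out(G_T)$ with the same property, for every finite $T\subset k$.

\section{The global theory}

\subsection{Admissible sets}
For $t_0\in k$, let $S:=\Spec k[t]_{(t-t_0)}$ and $G_S:=\pi_1(S)=\varprojlim_{T\not\ni t_0}G_T$.
Write $\alpha_S$ for the outer automorphism of $G_S$ induced by $\alpha$.

Let $A\subset k[t]$ be a finite set with $|A|\ge2$, whose members have distinct values at $t_0$.
Let $X_A\subset\Abb^1_S$ be the complement of their graphs.
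With a base point in the closed fiber, we have an exact sequence
\[ 1\to G_{A(t_0)}\to\pi_1(X_A)\to G_S\to1. \]
We say that $A$ is \emph{admissible at $t_0$} if $\pi_1(X_A)$ has an automorphism $\beta$ which preserves $G_{A(t_0)}$ and induces representatives of $\alpha_{A(t_0)}$ on $G_{A(t_0)}$ and of $\alpha_S$ on $G_S$.
We say that $A$ is \emph{admissible} if this holds for all but finitely many $t_0$.

We may always compose $\beta$ with conjugation by an element of $G_{A(t_0)}$.
In this way, given $a\in A$ and an inertia group $I_a\subset G_{A(t_0)}$ of its graph, we can arrange that $\beta(I_a)=I_a$.
The corresponding decomposition group $D_a\subset\pi_1(X_A)$ is an extension of $G_S$ by $I_a$.
Since $I_a$ is its own normalizer in $G_{A(t_0)}$, the group $D_a$ is the normalizer of $I_a$ in $\pi_1(X_A)$.
So $\beta(I_a)=I_a$ implies $\beta(D_a)=D_a$.

\begin{theorem}\label{thm:global}
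Every finite set $A\subset k[t]$ with $|A|\ge2$ is admissible.
\end{theorem}

We argue by induction on the degree, starting from the following case.

\begin{lemma}\label{lem:linear}
Suppose that the members of $A$ have degree $\le1$ and distinct values at $t_0$.
Then $A$ is admissible at $t_0$, with $\beta$ induced by a representative of $\gamma$.
\end{lemma}
\begin{proof}
Here $X_A$ is the complement of a set of lines, so $\gamma$ descends to $\pi_1(X_A)$, and it induces $\alpha_S$ on $G_S$.
The subgroup $G_{A(t_0)}$ is the image of $D_L/I_L=G$, where $L$ is the line $x=t_0$.
By \S\ref{subsec:alpha}, a representative preserving $D_L$ has the required properties.
\end{proof}

\subsection{Families of line arrangements}
Consider distinct polynomials
\[ v_i=m_i(t)\,u+r_i(t)\in k[t,u],\qquad 0\le i\le n,\quad n\ge2. \]
We view them as a family of lines $v=v_i$ in the $(u,v)$-plane, with parameter $t$.
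Whenever $m_i\ne m_j$, put
\[ b_{ij}:=-\frac{r_i-r_j}{m_i-m_j}. \]
The line $v=v_0$ is auxiliary and will provide base points.

\begin{proposition}\label{prop:transport}
Let $b\in k[t]$, and assume the following.
\begin{enumerate}
\item All $b_{ij}$ are polynomials, and they are different from $b$.
\item For all $i\ge1$, one has $m_0\ne m_i$, and $b_{0i}$ is not among the $b_{jl}$ with $j,l\ge1$.
\item The set $B$ consisting of $b$ and all the $b_{ij}$ is admissible.
\end{enumerate}
Then $A:=\{m_ib+r_i:1\le i\le n\}$ is admissible.
\end{proposition}
\begin{proof}
Choose $t_0$ at which $B$ is admissible and at which none of the nonzero polynomials $m_i-m_j$, $r_i-r_j$ vanishes.
This excludes finitely many values.
Let $\beta$ be an automorphism of $\pi_1(X_B)$ as in the definition of admissibility, chosen to preserve $I_b$ and $D_b$.

Use $u$ as the fiber coordinate on $X_B$.
Each difference $v_i-v_j$ with $i\ne j$ equals $(m_i-m_j)(u-b_{ij})$ or $r_i-r_j$, so it is a unit on $X_B$.
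Let $W\subset\Abb^1\times X_B$ be the complement of the sections $v_1,\ldots,v_n$, and let $N$ be the fundamental group of a fiber of $W\to X_B$.
The section $v_0$ gives a splitting
\[ \pi_1(W)=N\rtimes_\mu\pi_1(X_B),\qquad\mu:\pi_1(X_B)\to\Aut(N). \]

\emph{Step 1: the plane over $t_0$.}
Identify $(u,v)$ with $(x,y)$.
The fiber of $W$ over $t_0$ is $\Ucal_{\Lbf}$, where $\Lbf$ consists of the lines $v=v_i(t_0,u)$ for $i\ge1$, the vertical lines over $B(t_0)$, and the line at infinity.
Thus
\[ \Pi_{\Lbf}=N\rtimes_\mu G_{B(t_0)}. \]
The first factor is the image of $N_p$.
The second is the image of a decomposition group of the line $L_0$ given by $v=v_0(t_0,u)$.
By Lemma~\ref{lem:Np} and Theorem~\ref{thm:local}, some representative of $\gamma$ preserves both factors.
On the second factor it induces a representative of $\alpha_{B(t_0)}$, and so does $\beta$.
After conjugating by an element of that factor, $\gamma$ therefore acts on $\Pi_{\Lbf}$ as $(\theta,\beta)$, for some $\theta\in\Aut(N)$.
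In particular,
\begin{equation}\label{eq:equivariance}
\theta\,\mu(g)\,\theta^{-1}=\mu(\beta g)
\end{equation}
for all $g\in G_{B(t_0)}$.

\emph{Step 2: the group $\mu(G_{B(t_0)})$ contains $\Inn(N)$.}
Let $\Lbf'\subset\Lbf$ be obtained by deleting all vertical lines except those over the $b_{jl}(t_0)$ with $j,l\ge1$.
Then $\Ucal_{\Lbf'}$ is still a fibration with the same fiber.
So $N$ embeds in $\Pi_{\Lbf'}$, and the conjugation action of $\Pi_{\Lbf}$ on $N$ factors through $\Pi_{\Lbf'}$.
By (2), and because the members of $B$ have distinct values at $t_0$, the line $L_0$ passes through no multiple point of $\Lbf'$.
By Fact~\ref{fact:basic}(3), the factor $G_{B(t_0)}$ maps onto $\Pi_{\Lbf'}$.
This proves the assertion.

\emph{Step 3: equation~\eqref{eq:equivariance} holds for all $g\in\pi_1(X_B)$.}
Its two sides are homomorphisms $\mu_1,\mu_2:\pi_1(X_B)\to\Aut(N)$ which agree on the normal subgroup $G_{B(t_0)}$.
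Comparing their values at $ghg^{-1}$, for $h$ in this subgroup, shows that $\mu_2(g)^{-1}\mu_1(g)$ centralizes $\mu_2(G_{B(t_0)})=\mu(G_{B(t_0)})$.
By Step 2 it centralizes $\Inn(N)$.
Since $N$ has trivial center, $\mu_1(g)=\mu_2(g)$.
Thus $(\theta,\beta)$ is an automorphism of $\pi_1(W)$.

\emph{Step 4: restriction to $u=b$.}
By (1), the sections $v_0,\ldots,v_n$ remain disjoint over the graph of $b$.
So the pointed family $W\to X_B$ extends across this graph, and its restriction to the graph is $X_A\to S$.
Hence $\mu(I_b)=1$, and
\[ \pi_1(X_A)\cong N\rtimes_\mu(D_b/I_b). \]
Here $N$ is identified with $G_{A(t_0)}$ by transport along the path to $b(t_0)$, in the closed fiber, which defines $I_b$.
By Step 3, $(\theta,\beta)$ induces an automorphism of $\pi_1(X_A)$.
On $D_b/I_b=G_S$ it represents $\alpha_S$.

It remains to see that $\theta$ represents $\alpha_{A(t_0)}$.
Let $L$ be the vertical line $u=b(t_0)$ in the plane over $t_0$.
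The subgroup $N\times I_b\subset\Pi_{\Lbf}$ is the image of a decomposition group $D_L$, with $I_b$ the image of $I_L$.
The resulting map $G=D_L/I_L\to N=G_{A(t_0)}$ is the natural one, up to conjugation.
By \S\ref{subsec:alpha}, some representative of $\gamma$ preserves $N\times I_b$ and induces $\alpha_{A(t_0)}$ on $N$.
The representative $(\theta,\beta)$ also preserves $N\times I_b$.
This subgroup is its own normalizer in $\Pi_{\Lbf}$, because $I_b$ is its own normalizer in $G_{B(t_0)}$.
So the two representatives differ by conjugation by an element of $N\times I_b$, and they induce the same outer automorphism of $N$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:global}}
Let $d\ge2$, and assume the theorem for sets of polynomials of degree $<d$.

First let $A=\{t^d,r_2,\ldots,r_n\}$, with distinct $r_i$ of degree $<d$.
For $i\ge2$, choose a root $a_i\in k$ of $t^d-r_i$.
Choose also $a_0\in k$ different from these, and put $r_0:=a_0^d+c\,(t-a_0)$ with $c\in k$.
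Then $\deg r_0<d$, and $a_0$ is a root of $t^d-r_0$.
We apply Proposition~\ref{prop:transport} with $b=0$ and
\[ v_1=t^d,\qquad v_i=r_i-(t-a_i)\,u\quad(i\ne1). \]
The intersections are given by
\[ b_{1i}=-\frac{t^d-r_i}{t-a_i}\quad(i\ne1),\qquad b_{ij}=-\frac{r_i-r_j}{a_i-a_j}\quad(i,j\ne1,\ a_i\ne a_j). \]
All of them are polynomials of degree $<d$.
Those with both indices $\ge1$ are nonzero and independent of $c$, while each $b_{0i}$ is an injective function of $c$.
So for general $c$, the $v_i$ are distinct and conditions (1) and (2) hold.
Condition (3) holds by the induction hypothesis.
Hence $A$ is admissible.

Now let $A=\{m_it^d+r_i:1\le i\le n\}$ be any set of polynomials of degree $\le d$, with $m_i\in k$ and $\deg r_i<d$.
Choose $m_0\in k$ different from the other $m_i$, and let $r_0$ be a general constant.
We apply Proposition~\ref{prop:transport} with $v_i=m_iu+r_i$ and $b=t^d$.
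The $b_{ij}$ have degree $<d$, and conditions (1) and (2) hold as before.
The set $B$ consists of $t^d$ and polynomials of degree $<d$, so it is admissible by the case just treated.
Hence $A$ is admissible.\qed

\section{The proof of the main theorems}

\subsection{Polynomial covers}
We first show that $\alpha$ respects every cover of the line given by a polynomial.

\begin{lemma}\label{lem:polynomial}
Let $P\in k[t]$ be nonconstant, let $T\subset k$ be finite with $|T|\ge2$, and put $T':=P^{-1}(T)$.
Then $P_*:G_{T'}\to G_T$ satisfies $\alpha_T\circ P_*=P_*\circ\alpha_{T'}$, as outer homomorphisms.
\end{lemma}
\begin{proof}
By Theorem~\ref{thm:global}, the set $A:=T\cup\{P\}$ is admissible at some $t_0\notin T'$.
Choose $\beta$ accordingly, preserving $I_P$ and $D_P$.
It descends to $\pi_1(X_T)=G_S\times G_T$.
There it preserves $G_T$, and hence also its centralizer $G_S$.
So it is a product of representatives of $\alpha_S$ and $\alpha_T$.
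It also preserves the image of $D_P$, which is conjugate to the graph of the composite $G_S\twoheadrightarrow G_{T'}\to G_T$.
The lemma follows.
\end{proof}

\subsection{Triviality of $\alpha$}

\begin{lemma}\label{lem:belyi}
Let $E|k(t)$ be a finite Galois extension.
There are a monic polynomial $f\in k[t][z]$ and a finite set $A\subset k[t]$ with $|A|\ge2$, such that:
\begin{enumerate}
\item All critical values of $f$, as a polynomial in $z$, lie in $A$.
\item The field generated over $k(t)$ by $f^{-1}(A)$ contains $E$.
\item For no $t_0\in k$ is $f(t_0,z)$ invariant under a nontrivial affine substitution in $z$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $E$ as the splitting field of a nonconstant monic $h\in k[t][z]$, and put $f_0:=h(z^4+z^2+z)$.
Given a monic $f_i\in k[t][z]$ of degree $\ge2$, define
\[ f_{i+1}(z):=\prod_{\zeta}\bigl(z-f_i(\zeta)\bigr), \]
where $\zeta$ runs through the roots of $\partial f_i/\partial z$, with multiplicity.
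This is again a monic element of $k[t][z]$, and its degree is one less.
Stop when $f_r$ has degree one, and put $f:=f_r\circ\cdots\circ f_0$.
Since $f_{i+1}$ maps the critical values of $f_i$ to $0$, all critical values of $f$ lie in $k[t]$.
The roots of $f_0$ are mapped by $f$ to an element of $k[t]$ as well.
Any $A$ containing these values satisfies (1) and (2).

As $f$ is a monic polynomial in $z^4+z^2+z$, it has the form
\[ f=z^{4e}+e\,z^{4e-2}+e\,z^{4e-3}+(\text{terms of lower degree in }z) \]
for some $e\ge1$.
Invariance under $z\mapsto\xi z+\eta$ forces $\eta=0$ and $\xi^{4e-2}=\xi^{4e-3}=1$, which gives (3).
\end{proof}

\begin{proposition}\label{prop:alpha}
One has $\alpha=1$ in $\Out(G)$.
\end{proposition}
\begin{proof}
By compactness, it suffices to find, for each finite Galois extension $E|k(t)$, a representative of $\alpha$ inducing the identity on $\Gal(E|k(t))$.

Take $f$ and $A$ from Lemma~\ref{lem:belyi}.
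By Theorem~\ref{thm:global}, we can choose $t_0$ such that $A$ is admissible at $t_0$ and the reduced preimage $Z\subset\Abb^1_S$ of the graphs of $A$ under $f$ is finite \'etale over $S$.
Put
\[ P:=f(t_0,-),\qquad T:=A(t_0),\qquad T':=P^{-1}(T). \]
Then $T'$ is the closed fiber of $Z$.
Let $\chi:G_S\to\operatorname{Sym}(T')$ be the monodromy of $Z\to S$.
By Lemma~\ref{lem:belyi}(2), the map $G\to\Gal(E|k(t))$ factors through $\chi$.

The map $f:\Abb^1_S\smin Z\to X_A$ is finite \'etale and has connected fibers.
It defines an open subgroup $H\subset\pi_1(X_A)$ which surjects onto $G_S$, with $H_0:=H\cap G_T=P_*(G_{T'})$.
Identify $T'$ with the set of conjugacy classes in $H_0$ of inertia groups of finite points.
Then $H$ acts on $T'$ by conjugation, and this action is $\chi$.
By Lemma~\ref{lem:belyi}(3), the cover $P$ has no nontrivial deck transformation, so $H_0$ is its own normalizer in $G_T$.
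It follows that $H$ is the normalizer of $H_0$ in $\pi_1(X_A)$.

Let $\beta$ be as in the definition of admissibility.
By Lemma~\ref{lem:polynomial}, after conjugating by an element of $G_T$, we may assume that $\beta$ preserves $H_0$ and acts on it as a representative of $\alpha_{T'}$.
Then $\beta$ preserves $H$ and fixes every element of $T'$.
Consequently, $\beta(g)$ and $g$ induce the same permutation of $T'$ for all $g\in H$.
So the representative $\bar\beta$ of $\alpha_S$ induced by $\beta$ satisfies $\chi\circ\bar\beta=\chi$.
Any representative of $\alpha$ lifting $\bar\beta$ is as required.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:A}}\label{subsec:proofA}
By \S\ref{subsec:collineation} and compactness, it suffices to show that $\gamma$ induces an inner automorphism of $\Pi_{\Lbf}$ for each fibered $\Lbf$.
Let $A$ and $T$ be as in~\eqref{eq:fibered}, put $B:=A\cup T\cup\{t\}$, and choose $t_0$ at which the members of $B$ have distinct values.
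In particular $t_0\notin T$, so $\Pi_{\Lbf}$ is a quotient of $\pi_1(X_B)$.

By Lemma~\ref{lem:linear} and Proposition~\ref{prop:alpha}, some representative of $\gamma$ induces an automorphism $\beta$ of $\pi_1(X_B)$ which is the identity on $G_{B(t_0)}$.
Then $\beta$ preserves the decomposition group of the graph of $t$.
On the quotient $\pi_1(X_T)=G_S\times G_T$, it has the form $\bar\beta\times\mathrm{id}$, and it preserves a conjugate of the graph of the natural map $G_S\to G_T$.
So $\bar\beta$ induces the identity on $G_T$.

Hence $\beta$ is the identity on both ends of $1\to N_{\Lbf}\to\Pi_{\Lbf}\to G_T\to1$.
For $g\in\Pi_{\Lbf}$, the element $g^{-1}\beta(g)$ then lies in the center of $N_{\Lbf}$, which is trivial.
Thus $\beta$ is the identity on $\Pi_{\Lbf}$.\qed

\subsection{Proof of the Main Theorem}
Take $k=\Qbar$.
The Galois-stable arrangements containing $\Lbf_0$ are cofinal.
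By compactness, an automorphism of $\bar\pi_{\Lscr_0}$ therefore lifts to an automorphism of $\Pi$.
By Theorem~\ref{thm:A}, its outer class is induced by a collineation $g\circ\tau$, with $g\in\PGL_3(\Qbar)$ and $\tau\in\Gal(\Qbar|\Qbb)$.

For each Galois-stable $\Lbf\supset\Lbf_0$, this collineation preserves the subspace $\Ev(\Lbf)\subset\HH^1(\Pi)$, hence the set $\Lbf$.
It therefore fixes every $\Qbb$-rational line outside $\Lbf_0$.
Since $\tau$ fixes these lines as well, $g=1$.
So the given automorphism agrees with $\rho_{\Lscr_0}(\tau)$ on every $\Pi_{\Lbf}$.
It then also agrees with $\rho_{\Lscr_0}(\tau)$ on the fundamental group of $\Mcal_{0,4}$, which is a quotient of $\Pi_{\Lbf_0}$ via $x$.
This proves surjectivity.
Injectivity holds because $\Gal(\Qbar|\Qbb)$ acts faithfully on $\HH^1(\Pi)$.\qed

\subsection{Proof of Theorem~\ref{thm:B}}
To see that (1) implies (3), take $\Lbf'=\sigma\Lbf$.

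Assume (2).
By Theorem~\ref{thm:A}, the lift is induced by a collineation $g\circ\tau$ as above.
Since $\sigma$ acts trivially on $\HH^1(\Pi_{\Lbf_0})$, this collineation fixes the six lines of $\Lbf_0$.
Four of them are in general position, so $g=1$ and $\sigma=\tau$.
This gives (1).

Assume (3).
An isomorphism as in (3) induces a bijection $\Lbf\to\Lbf'$ which is the identity on $\Lbf_0$.
Three distinct lines $L_1,L_2,L_3\in\Lbf$ are concurrent if and only if the cup product of the classes $\{L_1,L_2\}$ and $\{L_1,L_3\}$ vanishes in $\HH^2(\Pi_{\Lbf})$.
Indeed, in the concurrent case both classes come from a free quotient, and otherwise the residue~\eqref{eq:residue} along $L_3$ is nonzero.
So the bijection preserves concurrency and non-concurrency.

The four triple points of $\Lbf_0$ form a projective frame.
Relative to a frame, von Staudt's constructions express sums and products of coordinates by incidences.
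Applied to the coefficients of a line $L$, written as polynomials in a primitive element, and to the minimal polynomial of that element, they give an arrangement containing $\Lbf_0$ and $L$ on which every bijection as above sends $L$ to a Galois conjugate.
Also, by Fact~\ref{fact:basic}(2), an isomorphism as in (3) descends to every subarrangement containing $\Lbf_0$.

Fix a representative of $\sigma$.
Let $\mathcal I_{\Lbf}(\sigma)$ be the set of isomorphisms as in (3) which lift this representative and send every line of $\Lbf$ to a Galois conjugate.
It is nonempty, by applying (3) to a sufficiently large arrangement $\Lbf^+\supset\Lbf$, which can be chosen independently of $\sigma$.
It is compact, because only finitely many $\Lbf'$ can occur and the groups $\Pi_{\Lbf}$ are finitely generated.
Hence $\varprojlim_{\Lbf}\mathcal I_{\Lbf}(\sigma)$ is nonempty.
An element of this limit gives an injective self-map of the set of lines which preserves each Galois orbit.
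The orbits are finite, so this map is bijective.
Thus the arrangements $\Lbf'$ are cofinal, and we obtain an automorphism of $\Pi$ lifting $\sigma$.
This gives (2).

For the last assertion, let $\GThat_{\Lbf}$ be the set of $\sigma\in\GThat$ with $\mathcal I_{\Lbf}(\sigma)\ne\varnothing$.
By the same compactness these sets are closed.
They decrease as $\Lbf$ grows, and we have just shown that their intersection is $\Gal(\Qbar|\Qbb)$.
The elements taking $Y$ to a Galois conjugate form an open neighborhood of this intersection in the compact group $\GThat$.
That neighborhood contains some $\GThat_{\Lbf}$, and the arrangement $\Lbf^+$ is as required.\qed

\end{document}
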